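# Forcing the Mitchell order to be linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any model of GCH, any coherent sequence of normal measures can be forced to become the complete list of normal measures, each of its members extending uniquely. In particular, any measurable cardinal can be forced to carry exactly one normal measure. The construction is compatible with supercompact, huge and rank-into-rank cardinals. This answers two questions of Solovay, Reinhardt and Kanamori, and proves Goldberg's conjecture that linearity of the Mitchell order is consistent with an extendible cardinal. Neither inner model theory nor the Ultrapower Axiom is used.

## 1. Introduction

For a normal measure $U$, let $j_U:V\to M_U$ be the ultrapower. The Mitchell order is defined by $U\lhd W$ iff $U\in M_W$. It is well-founded, and its minimal elements are the measures concentrating on non-measurable cardinals.

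Solovay, Reinhardt and Kanamori [SRK] asked:

* **Q1.** If $\kappa$ is $2^\kappa$-supercompact, must more than one normal measure on $\kappa$ concentrate on non-measurable cardinals?
* **Q2.** Must a strongly compact cardinal carry more than one normal measure?

Goldberg [Go, §2.1] conjectured that linearity of the Mitchell order is consistent with an extendible cardinal, which would answer both negatively. He pointed out that even forcing the least measurable cardinal to have a unique normal measure was an open problem.

### Previous results

Linearity holds in the inner models of Kunen [Ku] and Mitchell [Mi]. By work of Neeman and Schlutzenberg, it is consistent with a Woodin limit of Woodin cardinals (see [Go, §2.1]). It follows from the Ultrapower Axiom [Go], whose consistency with a supercompact cardinal is open.

Over an arbitrary ground model, Apter, Cummings and Hamkins [ACH] reduced the number of normal measures to $\kappa^+$. Friedman and Magidor [FM] obtained every smaller number by forcing over $L[U]$.

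Kaplan [K1] showed, from GCH alone, that the Magidor iteration puts the normal measures of the ground model in bijection with those of the extension. In [K2] he showed how to split each normal measure into a prescribed number of lifts. These methods do not lower the number of measures. The applications to strongly compact and supercompact cardinals in [GK] and [AKP] therefore *assume* linearity, or uniqueness of the minimal measure, in the ground model.

### New results

A *coherent sequence* is a function $\mathcal U$ on an ordinal $\theta$ such that each $\mathcal U(\alpha)=\langle U_{\alpha,\xi}:\xi<o(\alpha)\rangle$ is a possibly empty sequence of normal measures on $\alpha$, and
$$j_{U_{\alpha,\xi}}(\mathcal U\restriction\alpha)(\alpha)=\mathcal U(\alpha)\restriction\xi .$$
We also write $\mathcal U(\alpha)$ for its range, which is well-ordered by $\lhd$.

**Theorem A.** Assume GCH and let $\mathcal U$ be a coherent sequence on $\theta$. There is a forcing extension, preserving cofinalities and GCH, in which for every $\kappa<\theta$:

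1. each $U\in\mathcal U(\kappa)$ extends to exactly one normal measure $U^*$;
2. there are no other normal measures on $\kappa$;
3. $U^*\lhd W^*$ iff $U\lhd W$.

**Corollary B.** Assume GCH and let $U$ be a normal measure on $\kappa$. After a cofinality-preserving forcing of size at most $\kappa^{++}$, there is exactly one normal measure on $\kappa$, and it extends $U$.

For this, take $\mathcal U(\kappa)=\langle U\rangle$ and $\mathcal U(\alpha)=\emptyset$ for $\alpha<\kappa$. Since GCH can be forced while preserving measurability [Je], every measurable cardinal has a unique normal measure in some forcing extension.

**Theorem C.** Assume GCH. In each case below, the conclusion holds in a forcing extension preserving cofinalities and GCH.

1. Suppose $\kappa$ is supercompact with no inaccessible above it. Then $\kappa$ remains supercompact, and the Mitchell order is linear at every cardinal.
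2. Suppose $j:V\to M$ has critical point $\kappa$ and $M$ is closed under $j(\kappa)^{+6}$-sequences. Then $\kappa$ remains huge with target $j(\kappa)$, and the Mitchell order is linear at every cardinal $\le j(\kappa)$.
3. Suppose $\lambda$ is a limit ordinal and there is a nontrivial elementary $j:V_\lambda\to V_\lambda$ (the axiom I3). Then this remains true, and the Mitchell order is linear at every cardinal below $\lambda$.

Section 7 deduces the negative answers to Q1 and Q2, relative to one supercompact cardinal, and Goldberg's conjecture.

### The idea

A normal measure $U$ on $\kappa$ is determined by its traces on $\kappa^+$ many sets of size $\kappa$. We add a sequence $s$ that records the traces of each wanted measure at all sufficiently large closure points of that measure. Every unwanted measure is missed unboundedly often. The closure points of $U$ are so sparse that $s$ remains generic over $M_U$. We then add $\kappa^+$ clubs which compel every normal measure to be recorded by $s$, using a tree forcing through which ultrapowers lift in only one way.

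Several tools come from earlier work. Nonstationary supports, their fusion lemma, and generics that code themselves come from [FM]; see also [BU, K2, AKP]. Controlling lifts by tree forcing comes from [FT, FZ]. The forcing for $s$ is modelled on the usual forcing for a Kurepa tree.

**Conventions.** $q\le p$ means that $q$ is stronger. Posets are given a top element when needed. An ordinal is *accessible* if it is not a strongly inaccessible cardinal. The measure *derived* from an embedding $j$ with critical point $\kappa$ is $\{A:\kappa\in j(A)\}$.

## 2. Nonstationary support iterations

A condition $q$ is *$\mu$-closed* if every directed set of at most $\mu$ conditions below $q$ has a lower bound. The same then holds for directed sets of size at most $\mu$ that contain $q$. A poset is *locally ${<}\alpha$-closed* if the $\mu$-closed conditions are dense for every $\mu<\alpha$. Such a poset is ${<}\alpha$-distributive.

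Assume GCH. A *tame iteration* $P_\theta$ has an iterand $\dot R_\alpha$ at each inaccessible $\alpha<\theta$. This iterand is forced to be a locally ${<}\alpha$-closed subset of $H_{\alpha^{++}}$ that preserves cofinalities and GCH.

A condition is a function $p$ on a set of inaccessibles below $\theta$ that is nonstationary in every inaccessible $\le\theta$. Each $p(\alpha)\in H_{\alpha^{++}}$ is a $P_\alpha$-name for an element of $\dot R_\alpha$. We put $q\le p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and $q\restriction\alpha\Vdash q(\alpha)\le p(\alpha)$ for all $\alpha\in\operatorname{dom}p$.

Thus $|P_{\alpha+1}|\le|\alpha|^{++}$, and $|P_\alpha|\le\alpha^+$ if $\alpha$ is inaccessible or a limit of inaccessibles. For a generic $G$, write $G_\alpha$ for its restriction to $P_\alpha$ and $G(\alpha)$ for the filter on $R_\alpha$.

**Lemma 2.1.**

(a) $p\in G$ iff $p(\gamma)^{G_\gamma}\in G(\gamma)$ for all $\gamma\in\operatorname{dom}p$.

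(b) If $\mu$ is below every inaccessible greater than $\xi$, then in $V[G_{\xi+1}]$ the tail forcing has a dense subset in which decreasing sequences of length $\le\mu$ have lower bounds.

*Proof.* (a) If $q$ forces the right side, then $q\restriction\gamma$ forces $q(\gamma)$ and $p(\gamma)$ to be compatible whenever both are defined. So a common extension of $p$ and $q$ can be built coordinatewise, and density gives $p\in G$. The converse is immediate.

(b) Use the conditions whose coordinates above $\xi$ are forced to be $\mu$-closed. Given a name for a decreasing sequence of them, take coordinatewise lower bounds. As the domain, use the union of the domains above $\xi$ of all possible terms. This is a union of at most $\mu\cdot|P_{\xi+1}|$ sets, so it is nonstationary in every inaccessible. ∎

Let $\kappa$ be inaccessible and $C\subseteq\kappa$ a club disjoint from $\operatorname{dom}p$. For $\gamma<\kappa$, call $p(\gamma)$ *$C$-prepared* if it is forced to be $|\sup(C\cap\gamma)|^{++}$-closed. Since $\sup(C\cap\gamma)<\gamma$, any coordinate can be strengthened to be $C$-prepared.

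**Lemma 2.2 (fusion).** Let $\kappa$ be inaccessible, $p\in P_\kappa$, and $D_\xi\subseteq P_\kappa$ dense open for $\xi<\kappa$. There are $q\le p$ and a club $C$ such that for $\xi\in C$, the set
$$\{r\in P_{\xi+1}:r^\frown q\restriction(\xi,\kappa)\in D_\xi\}$$
is dense below $q\restriction(\xi+1)$.

*Proof.* For $i<\kappa$ we build decreasing $p_i\le p$, clubs $C_i$ disjoint from $\operatorname{dom}p_i$, and a continuous increasing sequence of ordinals $\nu_i\notin\operatorname{dom}p_i$. We require:

* for $l<i$, $\nu_i\in C_l$ and $p_i\restriction(\nu_l+1)=p_l\restriction(\nu_l+1)$;
* the coordinates of $p_i$ above $\nu_i$ are $C_i$-prepared;
* $p_i$ has the stated density property at $\xi=\nu_i$.

At stage $i$, choose $\nu_i$ and a lower bound $p'$ of the earlier conditions. At a successor stage, $p'$ is the previous condition. At a limit stage, take the union of the $p_l\restriction\nu_l$ below $\nu_i$; its domain avoids the club $\{\nu_l:l<i\}$. The point $\nu_i$ is in no earlier domain. At $\gamma>\nu_i$, a coordinatewise lower bound exists because $i\le\nu_i\le\sup(C_l\cap\gamma)$.

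Next choose a maximal antichain of $r\le p'\restriction(\nu_i+1)$, each with a tail $p_r$ such that $r^\frown p_r\le p'$ lies in $D_{\nu_i}$. Mix these tails into one, on the union of their domains. Choose $C_i$ and prepare the coordinates above $\nu_i$. This gives $p_i$.

Finally let $q=\bigcup_i p_i\restriction\nu_i$ and $C=\{\nu_i:i<\kappa\}$. ∎

**Lemma 2.3.** Let $\kappa$ be inaccessible. In (b) and (d), let $U\in V$ be a normal measure on $\kappa$.

(a) If $F\in V[G_\kappa]$ and $F(\xi)\in V[G_{\xi+1}]$ for all $\xi<\kappa$, there is $F'\in V$ such that $F(\xi)=F'(\xi)^{G_{\xi+1}}$ on a club of $V$.

(b) $M_U[G_\kappa]$ is closed under $\kappa$-sequences in $V[G_\kappa]$.

(c) Tame iterations preserve cofinalities and GCH.

(d) Let $I$ be generic over $M_U[G_\kappa]$ for the $\kappa$-th iterand of $j_U(P_\kappa)$. Then $G_\kappa*I$ and $j_U''G_\kappa$ generate an $M_U$-generic $H\subseteq j_U(P_\kappa)$. So $j_U$ lifts to $j:V[G_\kappa]\to M_U[H]$, and every element of $M_U[H]$ has the form $j(F)(\kappa)$.

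*Proof.* (a) Apply fusion to the sets of conditions that identify $\dot F(\xi)$ with a particular $P_{\xi+1}$-name, and mix these names.

(b) For $x:\kappa\to\mathrm{Ord}$, apply (a) to $F(\xi)=x\restriction\xi$, using Lemma 2.1(b). The names can be taken of size less than $\kappa$, so $F'\in M_U$. Even without $U$, this shows that the range of $x$ is covered by a set of size $\kappa$ in $V$, and that $2^\kappa=\kappa^+$ in $V[G_\kappa]$.

(c) Use induction on $\theta$. Only the case where $\theta$ is a limit of inaccessibles needs proof. Every sequence of ordinals of length less than $\theta$ appears at an earlier stage, and $|P_\theta|\le\theta^+$. This leaves only $\theta^+$ and $2^\theta$. For inaccessible $\theta$, use the last remark in (b). For singular $\theta$, a collapsed $\theta^+$ would have cofinality less than $\theta$, and $2^\theta=\theta^{\operatorname{cf}\theta}$ is computed at an earlier stage.

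(d) For $p\in P_\kappa$ we have $j_U(p)\restriction(\kappa+1)=p$. So the conditions $r^\frown j_U(p)\restriction(\kappa,j_U(\kappa))$, with $p\in G_\kappa$ and $r\le p$ in $G_\kappa*I$, form a directed set. It meets a dense open set $[\xi\mapsto D_\xi]_U$ by fusion, since $\kappa\in j_U(C)$. ∎

## 3. A tree forcing

Assume GCH and let $\kappa$ be inaccessible. Fix $Y=\langle Y_\beta:\beta<\kappa^+\rangle$, where $Y_\beta\subseteq\bigcup_{\alpha<\kappa}{}^\alpha\alpha$. We will add functions $f_\beta:\kappa\to\kappa$ such that $f_\beta\restriction\nu\in Y_\beta$ at every inaccessible closure point $\nu<\kappa$.

A *node* is a function $t:d\times\alpha\to\alpha$, where $0\in d\subseteq\kappa^+$, $|d|<\kappa$ and $0<\alpha<\kappa$, whose rows $t_\beta=t(\beta,\cdot)$ satisfy:

> if $\nu\le\alpha$ is inaccessible and closed under $t_\beta$, then $t_\beta\restriction\nu\in Y_\beta$.

Call $d$ the *support* and $\alpha=\operatorname{ht}t$ the *height*. Two facts are immediate.

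* **(N1)** A directed union of fewer than $\kappa$ nodes is a node, provided its height is accessible or is attained by one of them.
* **(N2)** If $u:d'\times\alpha'\to\alpha'$ is included in a node, $0\in d'$ and $\alpha'>0$, then $u$ is a node.

A *condition* of $Q=Q(Y)$ is a set $p$ of nodes that is a tree under inclusion, has a least element $\operatorname{root}p$, and satisfies:

* **(Q1)** The immediate successors of a node $t\in p$ have accessible height greater than $\operatorname{ht}t$. If $\operatorname{ht}t$ is inaccessible, there is exactly one. Otherwise, for each $\gamma<\kappa$ there is exactly one whose value at $(0,\operatorname{ht}t)$ is $\gamma$.
* **(Q2)** If the union of a chain in $p$ is a node, it belongs to $p$.

Write $t^p_\gamma$ for the successor corresponding to $\gamma$. At inaccessible heights it does not depend on $\gamma$. Put $p|t=\{u\in p:u\supseteq t\}$.

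To build a condition, it suffices to give a root and a successor rule as in (Q1). At limit levels one keeps exactly those unions of branches that are nodes. For example, with support $\{0\}$, extend a node of height $\alpha$ by the constant $\gamma$ to height $\max(\alpha,\gamma)+1$, using only $\gamma=0$ at inaccessible $\alpha$. So conditions exist.

By (N2) and (Q2), incomparable nodes of $p$ have a greatest common predecessor $t$, and they disagree at $(0,\operatorname{ht}t)$. Thus **a node of $p$ is determined by its row $0$**. In particular $|p|=\kappa$ and $Q\subseteq H_{\kappa^+}$.

Put $q\le p$ if every $t\in q$ includes a node of $p$ of the same height. That node is unique; call it $\pi_p(t)$. The map $\pi_p$ preserves inclusion, and (Q1) gives
$$\pi_p(t^q_\gamma)\supseteq(\pi_p t)^p_\gamma,\qquad\text{hence}\qquad q|t^q_\gamma\le p|(\pi_pt)^p_\gamma. \tag{1}$$

**Lemma 3.1.** Let $A\subseteq Q$ be directed. Suppose $r=\bigcup_{p\in A}\operatorname{root}p$ is a node and $|A|\le\operatorname{ht}r$. Then $A$ has a lower bound with root $r$.

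*Proof.* Call a node $t$ *threaded* if it includes, for each $p\in A$, a node $t[p]\in p$ of height $\operatorname{ht}t$, and $t=\bigcup_p t[p]$.

Suppose $u_p\in p$ for $p\in A$, that $u_p\subseteq u_q$ whenever $q\le p$, and that $u=\bigcup_p u_p$ is a node. Then $u$ is threaded. Indeed, the nodes $\pi_p(u_q)$ for $q\le p$ are included in $u$, so they form a chain in $p$. Its union includes $u_p$, has height $\operatorname{ht}u$, and lies in $p$ by (N2) and (Q2). In particular, $r$ is threaded.

For threaded $t$, define its successor corresponding to $\gamma$ to be $\bigcup_p t[p]^p_\gamma$. This union is directed by (1). Its height exceeds $\operatorname{ht}t\ge|A|$, and is either attained or of cofinality at most $|A|$. Either way the height is accessible. So the union is a node, and it is threaded by the previous paragraph.

A node that is the union of a chain of threaded nodes is threaded, by (N2) and (Q2). So this rule builds a condition with root $r$ all of whose nodes are threaded. It is a lower bound of $A$. ∎

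**Lemma 3.2.** $Q$ is locally ${<}\kappa$-closed. For every $x\subseteq\kappa^+\times\kappa$ of size less than $\kappa$, the conditions with $x\subseteq\operatorname{dom}(\operatorname{root}p)$ are dense.

*Proof.* By (Q1), we can move the root to an arbitrarily large accessible height. If its height exceeds $\mu$, the condition is $\mu$-closed by (N1) and Lemma 3.1.

By distributivity, it remains to put a single $\beta$ into the support of the root. If $\beta$ is in the support of some $t\in p$, pass to $p|t$. Otherwise, assume the root has accessible height, and add a row $\beta$ to the nodes of $p$ by recursion, keeping only those limits that remain nodes.

At the root and at successor steps, we must fill an interval $[\alpha,\alpha')$, with $\alpha'$ accessible, without creating an inaccessible closure point in $(\alpha,\alpha']$. If the inaccessibles below $\alpha'$ are bounded by some $\rho<\alpha'$, use the constant $\rho$. Otherwise $\alpha'$ is a singular cardinal. Take a club $c\subseteq\alpha'$ of order type $\operatorname{cf}\alpha'<\min c$, and use $\xi\mapsto\min(c\setminus(\xi+1))$. The new closure points are limit points of $c$, hence singular. ∎

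**Lemma 3.3 (tree fusion).** For $\alpha<\kappa$, let $D_\alpha$ be dense below $p$ and consist of conditions whose roots have accessible height. There is $q\le p$ with the same root such that, whenever $u$ is an immediate successor of $t$ in $q$, some $p_u\in D_{\operatorname{ht}t}$ has root $u$ and satisfies $q|u\le p_u$.

Consequently, for arbitrary dense open sets $D_\alpha$, densely many $q$ satisfy $q|u\in D_{\operatorname{ht}t}$ for all such $t,u$.

*Proof.* Build $q$ together with conditions $p_t$ with root $t$, decreasing along branches and starting from $p$.

Given $p_t$, for each immediate successor $v$ of $t$ in $p_t$, choose an extension of $p_t|v$ in $D_{\operatorname{ht}t}$. Declare its root $u$ to be an immediate successor of $t$ in $q$, and call the extension $p_u$.

Suppose the union $t$ of a branch of limit length is a node. The length is at most $\operatorname{ht}t$, so Lemma 3.1 supplies $p_t$.

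Every $u\supseteq t$ in $q$ is the root of $p_u\le p_t$. Hence $q|t\le p_t$. ∎

For a generic $g\subseteq Q$, let $f=\bigcup_{p\in g}\operatorname{root}p$. By Lemma 3.2, $f:\kappa^+\times\kappa\to\kappa$. Put $b_p=\{t\in p:t\subseteq f\}$.

**Lemma 3.4.**

(a) If $\nu<\kappa$ is inaccessible and closed under $f_\beta$, then $f_\beta\restriction\nu\in Y_\beta$.

(b) For $p\in g$, the set $b_p$ is a branch whose heights form a club in $\kappa$. It equals $\{t\in p:t_0\subseteq f_0\}$, and $p|t\in g$ for $t\in b_p$.

(c) If the heights in $b_p$ are unbounded, then $p\in g$. Hence $f$ determines $g$.

(d) $Q$ preserves cofinalities and GCH.

*Proof.* (a) is immediate.

(b) For $q\le p$ in $g$, the node $\pi_p(\operatorname{root}q)$ lies in $b_p$. These nodes have unbounded heights. Any $t\in p$ with $t_0\subseteq f_0$ lies below one of them, and then $q\le p|t$. The heights form a closed set by (N2) and (Q2).

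(c) Let $q_0\in g$ force that $b_p$ is unbounded. Let $D$ consist of the conditions whose root has accessible height and includes a node of $p$ of that height. We claim $D$ is dense below $q_0$.

Start with $r_0\le q_0$. Given $r_n$ with root $t^n$, let $v^n\in p$ be minimal among the nodes of height at least $\operatorname{ht}t^n$ that are compatible with $t^n$ as functions. It exists by the choice of $q_0$. It is unique, since two such nodes would disagree in row $0$ below $\operatorname{ht}t^n$.

Choose $r_{n+1}\le r_n$ with a higher root whose domain includes $\operatorname{dom}v^n$. Uniqueness gives $v^n\subseteq v^{n+1}$, and hence $v^n\subseteq t^{n+1}$. The lower bound with root $\bigcup_n t^n$ lies in $D$, as witnessed by $\bigcup_n v^n$. This proves the claim.

Apply Lemma 3.3 to any member of $D$ below $q_0$, with every $D_\alpha=D$. In the resulting condition, the root and all successor nodes include nodes of $p$ of the same height. So do the limit nodes, by (N2) and (Q2). Thus extensions of $p$ are dense below $q_0$.

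(d) $Q$ is ${<}\kappa$-distributive and has size at most $\kappa^+$. Given a name for $x:\kappa\to\mathrm{Ord}$, apply tree fusion to the sets deciding $\dot x\restriction\alpha$. For the resulting $q\in g$, the sequence $x$ is computed from $b_q$ and a ground model function on $q$. Hence its range is covered by a ground model set of size $\kappa$, and there are only $\kappa^+$ subsets of $\kappa$ in the extension. ∎

## 4. The main iteration

Assume GCH and fix a coherent sequence $\mathcal U$. We define a tame iteration. At each inaccessible $\kappa$ it adds an ordinal $\delta^\kappa<\kappa^+$, a sequence $s^\kappa$ of length $\kappa^+$, and a function $f^\kappa:\kappa^+\times\kappa\to\kappa$.

Work in $V[G_\kappa]$, and let $\mathcal H$ be its $H_{\kappa^+}$. In this section, $U$ and $W$ range over the normal measures on $\kappa$ **in $V$**. By Lemma 2.3(b), $\mathcal H\subseteq M_U[G_\kappa]$.

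### Traces

Let $\mathcal F=({}^\kappa V_\kappa)^V$. For $h,x\in\mathcal H$, define $\varphi_U(h,x)$ as follows. Suppose $h\in\mathcal F$, and $[h]_U$ is a $P_\kappa$-name whose value is a function sending $x$ to an ordinal $\rho<\kappa^+$. Then $\varphi_U(h,x)=\rho$. Otherwise $\varphi_U(h,x)=0$.

For a sequence $\sigma:\beta\to\mathcal H$ with $\beta<\kappa^+$, the *trace* of $U$ on $\sigma$ is
$$\tau_U(\sigma)=\langle\varphi_U(\sigma(\xi),\sigma\restriction\zeta):(\xi,\zeta)\in\beta\times\beta\rangle\in\mathcal H .$$
A nonzero limit $\gamma<\operatorname{lh}\sigma$ is *$U$-active* if all values of $\tau_U(\sigma\restriction\gamma)$ are below $\gamma$. We say $U$ *fails at $\gamma$* if $\gamma$ is $U$-active and $\tau_U(\sigma\restriction\gamma)\notin\sigma(\gamma)$. This depends only on $\sigma\restriction(\gamma+1)$.

### The recording forcing

A condition of $S$ is a pair $(\sigma,a)$, where $\sigma\in\mathcal H^{<\kappa^+}$ and $a\subseteq\mathcal U(\kappa)$ has size at most $\kappa$. Put $(\sigma',a')\le(\sigma,a)$ if $\sigma'\supseteq\sigma$, $a'\supseteq a$, and no member of $a$ fails for $\sigma'$ at any $\gamma\ge\operatorname{lh}\sigma$.

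Directed sets of size at most $\kappa$ have lower bounds, given by unions. Conditions with the same $\sigma$ are compatible, so $S$ is $\kappa^{++}$-cc. As $|S|\le\kappa^{++}$, it preserves cofinalities and GCH.

We can *pad* $(\sigma,a)$ to any length. Put arbitrary entries at new non-limit positions, and put $\{\tau_W(\sigma'\restriction\gamma):W\in a\}$ at each new limit position $\gamma$ of the extension $\sigma'$.

So a generic $K\subseteq S$ gives a surjection $s:\kappa^+\to\mathcal H$. This sequence determines $K$: the filter consists of the $(\sigma,a)$ such that $\sigma\subseteq s$ and no member of $a$ fails for $s$ at any $\gamma\ge\operatorname{lh}\sigma$. Indeed, these pairs form a filter containing $K$.

Define
$$\delta_U=\sup\{\gamma+1:U\text{ fails for }s\text{ at }\gamma\}\le\kappa^+ .$$

**Lemma 4.1.** $\delta_U<\kappa^+$ iff $U\in\mathcal U(\kappa)$.

*Proof.* If $U\in\mathcal U(\kappa)$, it is dense to put $U$ into $a$.

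Suppose $U\notin\mathcal U(\kappa)$, and fix $(\sigma,a)$. For $W\in a$ choose $A\in U\setminus W$. Let $h_W(\alpha)$ be the check name of the function $\emptyset\mapsto\chi_A(\alpha)$. Then $\varphi_U(h_W,\emptyset)\ne\varphi_W(h_W,\emptyset)$.

Pad $\sigma$ to length $\kappa^+$, listing all the $h_W$. The $U$-active points form a club. At every sufficiently large such point, the trace of $U$ differs from the trace of each $W\in a$, so $U$ fails there. By density, $U$ fails for $s$ unboundedly often. ∎

The next lemma is the reason for recording traces only at active points. For $U\in\mathcal U(\kappa)$, let $S_U$ be the recording forcing at stage $\kappa$ of $j_U(P_\kappa)$. By coherence and Lemma 2.3(b), it is the suborder of $S$ on the pairs $(\sigma,a)$ with $W\lhd U$ for all $W\in a$. Here $M_U[G_\kappa]$ computes $\varphi_W$ correctly, because $\mathcal F\subseteq M_U$.

**Lemma 4.2.** If $U\in\mathcal U(\kappa)$, then $K\cap S_U$ is generic over $M_U[G_\kappa]$.

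*Proof.* It is a filter, by the description of $K$. Let $D\in M_U[G_\kappa]$ be dense in $S_U$, and let $(\sigma,a)\in S$. Put $a_0=\{W\in a:W\lhd U\}$.

In $M_U[G_\kappa]$, choose for every $\sigma'\in\mathcal H^{<\kappa^+}$ an extension $(\sigma'',a'')\in D$ of $(\sigma',a_0)$. Let $L(\sigma')=\operatorname{lh}\sigma''$. The function $L$ has a name in $j_U(V_\kappa)$.

If $W\in a\setminus a_0$, then $W=U$ or $U\lhd W$. In the second case, $M_W$ computes $j_U(V_\kappa)$ as a transitive set of size $\kappa^+$. So in both cases the name belongs to $j_W(V_\kappa)$, and equals $[h_W]_W$ for some $h_W\in\mathcal F$.

Pad $(\sigma,a)$ to $(\sigma',a)$, where $\sigma'$ has successor length and lists all these $h_W$. Take the chosen $(\sigma'',a'')$. For $W\in a\setminus a_0$ and a limit $\gamma\in[\operatorname{lh}\sigma',\operatorname{lh}\sigma'')$, the trace $\tau_W(\sigma''\restriction\gamma)$ takes the value
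$$\varphi_W(h_W,\sigma')=L(\sigma')>\gamma .$$
So $\gamma$ is not $W$-active, and $W$ does not fail there. Members of $a_0$ do not fail there either, since $(\sigma'',a'')\le(\sigma',a_0)$.

Hence $(\sigma'',a\cup a'')$ extends both $(\sigma,a)$ and a member of $D$. ∎

### The sets $Y_\beta$

Work in $V[G_\kappa][K]$. A *code* for $x\in\mathcal H$ is a well-founded relation $E$ on $\kappa$ whose collapsing map sends $0$ to $x$. Take the first code listed by $s$, and let $x^*(\alpha)$ be the set coded by $E\cap(\alpha\times\alpha)$. Then $j(x^*)(\kappa)=x$ for every elementary embedding $j$ with critical point $\kappa$.

For $h\in\mathcal F$ and $x\in\mathcal H$, let $\varphi^*_{h,x}(\alpha)=h(\alpha)^{G_\alpha}(x^*(\alpha))$, provided $h(\alpha)$ is a $P_\alpha$-name and this expression defines an ordinal below $\alpha^+$. In all other cases, including $h\notin\mathcal F$, let $\varphi^*_{h,x}(\alpha)=0$.

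For $0<\beta<\kappa^+$, let $e$ be the first surjection $\kappa\to\beta$ listed by $s$, and put
$$\tau^*_\beta(\alpha)=\{((\xi^*(\alpha),\zeta^*(\alpha)),\ \varphi^*_{s(\xi),s\restriction\zeta}(\alpha)):\xi,\zeta\in e''\alpha\}.$$
Put $\tau^*_0(\alpha)=\emptyset$.

For a sequence $\sigma$ and a relation $\tau$, let $\operatorname{err}(\sigma,\tau)$ be the supremum of $\gamma+1$ over the nonzero limits $\gamma<\operatorname{lh}\sigma$ such that $\tau\restriction(\gamma\times\gamma)$ is a function $\gamma\times\gamma\to\gamma$ not belonging to $\sigma(\gamma)$.

Let $Y_\beta$ consist of the rows $f^\alpha_{\bar\beta}$, where $\alpha<\kappa$ is inaccessible, $\bar\beta=\beta^*(\alpha)$ is an ordinal below $\alpha^+$, and:

* **(Y1)** $s^\alpha(\bar\beta)=s(\beta)^*(\alpha)$;
* **(Y2)** if $\delta^\alpha\le\bar\beta$, then $\delta^\alpha=\operatorname{err}(s^\alpha\restriction\bar\beta,\tau^*_\beta(\alpha))$.

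Each $Y_\beta$ lies in $V[G_\kappa]$, since $S$ adds no $\kappa$-sequences. It contains at most one function of each length. The definition of $Y$ uses only $s$, $\mathcal F$ and the iteration below $\kappa$ with its generic. **It does not mention any measure on $\kappa$.**

The iterand $R_\kappa$ chooses $\delta^\kappa<\kappa^+$ by atomic forcing, adds $s^\kappa=s$ by $S$, and then adds $f^\kappa=f$ by $Q(Y)$. Write $g$ for the last generic. Using nice names, $R_\kappa\subseteq H_{\kappa^{++}}$. By Section 3, it is locally ${<}\kappa$-closed and preserves cofinalities and GCH. So the iteration is tame. Also $P_{\kappa+1}$ is $\kappa^{++}$-cc, since each of its four factors is.

### Which embeddings lift

A *$\kappa$-embedding* is an elementary $j:N[G_\kappa]\to M[H]$ with critical point $\kappa$, possibly in an outer model, such that:

* $j$ lifts an embedding $N\to M$, and $H=j(G_\kappa)$;
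* $N$ is $V$ or some $V_\lambda\models\mathrm{ZFC}$ with $\lambda>\kappa$;
* $M$ is transitive and $V_{\kappa+1}\subseteq M\subseteq V$;
* the measure $U$ derived from $j\restriction N$ belongs to $V$.

Then $j(P_\kappa)\restriction\kappa=P_\kappa$ and $H_\kappa=G_\kappa$. By elementarity $M[H]$ has the same cardinals as $M$, so it computes $\kappa^+$ correctly. Let $\delta',s',f'$ be the objects that $H$ adds at stage $\kappa$.

**Lemma 4.3.** For a $\kappa$-embedding $j$, the following are equivalent:

1. $f_\beta\in j(Y_\beta)$ for all $\beta<\kappa^+$;
2. $(\delta',s',f')=(\delta_U,s,f)$.

*Proof.* The factor map $k:j_U(V_\kappa)\to j(V_\kappa)$, given by $[h]_U\mapsto j(h)(\kappa)$, is elementary. It fixes $\kappa$, $\kappa^+$, $P_\kappa$ and each element of $P_\kappa$. So it lifts to the extensions by $G_\kappa$. The lift fixes all subsets of $\kappa$, hence all elements of $\mathcal H$. It follows that
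$$j(\varphi^*_{h,x})(\kappa)=\varphi_U(h,x),\qquad\text{and so}\qquad j(\tau^*_\beta)(\kappa)=\tau_U(s\restriction\beta).$$

Evaluate the definition of $j(Y_\beta)$ at $\alpha=\kappa$. It says that $f_\beta\in j(Y_\beta)$ iff $f_\beta=f'_\beta$, $s'(\beta)=s(\beta)$, and
$$\delta'\le\beta\ \Longrightarrow\ \delta'=\operatorname{err}(s'\restriction\beta,\tau_U(s\restriction\beta)).$$
When $s'=s$, this error is $\sup\{\gamma+1:\gamma<\beta,\ U\text{ fails at }\gamma\}$. Since $\delta'<\kappa^+$, the implication holds for all $\beta$ iff $\delta'=\delta_U$. ∎

**Lemma 4.4.** Suppose $j$ satisfies the conditions of Lemma 4.3 and has been lifted further to $N[G_\kappa][K]$. For $p\in g$, the tree $j(p)$ has a node with row $0$ equal to $f_0$. Let $u_p$ be its unique immediate successor. Then
$$\{j(p)|u_p:p\in g\}$$
is directed, and meets every dense open subset of $j(Q)$ of the form $j(\langle D_\alpha:\alpha<\kappa\rangle)(\kappa)$.

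*Proof.* By Lemma 3.4(b) and elementarity, $j''b_p$ is the set of nodes of $j(p)$ whose row $0$ is a proper initial segment of $f_0$. Since $f_0\in M[H]$, this chain belongs to the target model.

Its union has height $\kappa$, and each of its rows is some $f_\beta$, placed at index $j(\beta)$. The requirement for being a node holds below $\kappa$ because each $j(t)$ is a node. It holds at $\kappa$ because $f_\beta\in j(Y_\beta)$. So the union lies in $j(p)$ by (Q2). It has a unique successor because $\kappa$ is inaccessible.

If $q\le p$ are in $g$, then $j(q)|u_q\le j(p)|u_p$ by (1). This gives directedness.

We may assume each $D_\alpha$ is dense open. Take $q\in g$ as in the last sentence of Lemma 3.3. By elementarity, $j(q)|u_q\in j(\langle D_\alpha\rangle)(\kappa)$. ∎

## 5. Proof of Theorem A

Force with $P_\theta$. It suffices to consider inaccessible $\kappa<\theta$. By Lemma 2.1(b), later stages change neither the normal measures on $\kappa$ nor their Mitchell order. So we work in $V[G_{\kappa+1}]$.

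**Every $U\in\mathcal U(\kappa)$ extends.** By Lemmas 4.1 and 4.2, $\delta_U<\kappa^+$ and $K\cap S_U$ is generic over $M_U[G_\kappa]$. The model $M_U[G_\kappa][K\cap S_U]$ has the same $\mathcal H$, $\mathcal F$ and $s$. So it computes the same $Y$ and $Q$, and $g$ is generic over it.

Thus $(\delta_U,K\cap S_U,g)$ is generic for stage $\kappa$ of $j_U(P_\kappa)$. Lemma 2.3(d) gives a $\kappa$-embedding $j$ with $(\delta',s',f')=(\delta_U,s,f)$.

Every dense set in the target has the form $j(\langle D_\alpha\rangle)(\kappa)$. Since $S$ is ${\le}\kappa$-distributive, $j''K$ generates a generic filter. So $j$ lifts to $V[G_\kappa][K]$, where the same representation of dense sets holds. Lemma 4.4 then lifts $j$ through $g$. The construction takes place in $V[G_{\kappa+1}]$, so the derived measure is a normal measure there extending $U$.

**No other measure extends.** We use Hamkins's gap forcing theorem [Ha] in the following form.

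> Suppose a forcing factors as $A*\dot B$, where $A$ is nontrivial, $|A|<\mu$, and $\dot B$ is forced to be ${\le}\mu$-strategically closed. Let $j:V[G]\to M[H]$ be the ultrapower by a normal measure on some $\kappa>\mu$, with $M=\bigcup_\eta j(V_\eta)$ and $H=j(G)$. Then $M=V\cap M[H]$, and $j\restriction x\in V$ for every $x\in V$.

It applies by Lemma 2.1(b), factoring after the first inaccessible stage.

Let $Z$ be a normal measure on $\kappa$ in $V[G_{\kappa+1}]$, with ultrapower $j$. Then $U=Z\cap V$ belongs to $V$, and $j\restriction V[G_\kappa]$ is a $\kappa$-embedding.

For each $\beta$, the cardinal $\kappa$ is an inaccessible closure point of $j(f_\beta)$, and $j(f_\beta)\restriction\kappa=f_\beta$. By Lemma 3.4(a) and elementarity, $f_\beta\in j(Y_\beta)$. Lemma 4.3 gives
$$(\delta',s',f')=(\delta_U,s,f). \tag{2}$$
In particular $\delta_U<\kappa^+$, so $U\in\mathcal U(\kappa)$ by Lemma 4.1.

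**The extension is unique.** We first claim that for every $F:\kappa\to V$ in $V[G_{\kappa+1}]$, there is $F'\in V$ with
$$F(\alpha)=F'(\alpha)^{G_{\alpha+1}}\quad\text{for all inaccessible }\alpha\text{ in a club.} \tag{3}$$

By tree fusion, take $q\in g$ such that $q|u$ decides $\dot F(\operatorname{ht}t)$ whenever $u$ is an immediate successor of $t$. At an inaccessible height $\alpha$, the tree $q$ has at most one node, because $Y_0$ has at most one function of length $\alpha$. That node has only one successor.

So on the inaccessible heights of $b_q$, the function $F$ agrees with a function $\kappa\to V$ in $V[G_\kappa][K]$. That function lies in $V[G_\kappa]$ by distributivity. Lemma 2.3(a) now gives (3).

Next we show that $j\restriction V=j_U$. Let $k:M_U\to M$ be the factor map. Any $x\in M$ is $j(F)(\kappa)$ for some $F:\kappa\to V$. By (3) and the $\alpha^{++}$-cc of $P_{\alpha+1}$, there is $E\in V$ such that $E(\alpha)$ is a function on $\alpha^+$ with $F(\alpha)$ in its range, for $Z$-almost all $\alpha$. So for some $\rho<\kappa^+$,
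$$x=j(E)(\kappa)(\rho)=k([E]_U(\rho)).$$
Thus $k$ is onto, and $M=M_U$.

By (2), $U$ determines $\delta',s',f'$. These determine the filter $H(\kappa)$, by the description of $K$ and Lemma 3.4(c), applied over $M_U[G_\kappa]$.

For $A\subseteq\kappa$, choose $F'$ as in (3) for the characteristic function of $A$. Then
$$A\in Z\iff([F']_U)^{H_{\kappa+1}}=1 .$$
The right side depends on $Z$ only through $U$. So $U$ has only one normal extension $U^*$.

**The order is preserved.** Suppose $U\lhd W$ in $\mathcal U(\kappa)$. The model $V[G_{\kappa+1}]$ satisfies that, for all $\alpha<\kappa$, every member of $\mathcal U(\alpha)$ extends to a normal measure. Apply $j_{W^*}$, which extends $j_W$. By coherence, $U$ extends to a normal measure in $M_{W^*}$.

That model contains all subsets of $\kappa$, so the measure is normal in $V[G_{\kappa+1}]$. By uniqueness it is $U^*$. Hence $U^*\lhd W^*$. The converse follows because $\mathcal U(\kappa)$ is linearly ordered and $\lhd$ is well-founded. ∎

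## 6. Proof of Theorem C

We force twice. The first iteration adds a coherent sequence containing the measure derived from a large cardinal embedding. The second is the main iteration. One lifting lemma serves for both.

### Master conditions

Let $j:N\to M$ have critical point $\kappa=\kappa_0$, and put $\kappa_{i+1}=j(\kappa_i)$. Let $P$ be a tame iteration. We consider two settings.

* **(I)** $N=V$, and $P=P_{\kappa_n+1}$ is an initial segment of $j(P)$. The model $M$ is closed under $\chi$-sequences, where $\chi\ge\kappa_n^{+4}$ and $(\kappa_n,\chi]$ contains no inaccessible.
* **(II)** $N=M=V_\lambda$ with $\lambda=\sup_i\kappa_i$, $P=P_\lambda$, and $j(P_\alpha)=P_{j(\alpha)}$ for $\alpha<\lambda$.

In either setting, suppose $p_0\in P_{\kappa+1}$ has the following property.

> **(†)** Whenever $H\subseteq j(P_\kappa)$ is $V$-generic, $p_0\in H$ and $j''H_\kappa\subseteq H$, the pointwise image of $H(\kappa)$ under the lift $N[H_\kappa]\to M[H]$ has a lower bound in $j(R_\kappa)$.

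**Lemma 6.1.** Some $p_1\le p_0$ in $P$ forces the following.

In (I), $j$ lifts in a further extension to $j^+:V[G]\to M[H]$ with $H_{\kappa_n+1}=G$. For each cardinal $\eta\ge\kappa_n^{++}$ with $\eta^{++}\le\chi$, there is an ultrapower embedding $j':V[G]\to M'$ in $V[G]$, with $M'$ closed under $\eta$-sequences. Moreover $j^+=k\circ j'$ for an elementary $k$ that fixes all sets of hereditary size at most $\eta$. If $n=0$, we can take $p_1=p_0$.

In (II), $j$ lifts to an elementary $j^+:V[G]_\lambda\to V[G]_\lambda$ with $j^+(G_\alpha)=G_{j(\alpha)}$.

*Proof.* Let $i$ range over $i\le n$ in (I), and over $i<\omega$ in (II). Note that $j\restriction H_{\kappa_i^{++}}\in M$.

We define a condition $m$ with $m\restriction(\kappa+1)=p_0$. In $(\kappa_i,\kappa_{i+1}]$, its domain is the union of the domains of $j(r)$ for $r\in P_{\kappa_i+1}$. This is a union of at most $\kappa_i^{++}$ sets, so it is a permitted domain. For $\gamma$ in it, let $m(\gamma)$ name a lower bound, if one exists, of
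$$A_\gamma=\{j(r)(\gamma)^{H_\gamma}:r\in H_{\kappa_i+1},\ \gamma\in\operatorname{dom}j(r)\}.$$
Then $m\in j(P)$ in (I), and $m\in P$ in (II).

Let $H\ni m$ be $V$-generic. We show by induction on $\gamma$ that $A_\gamma\subseteq H(\gamma)$. Recall that $j(r)\restriction(\kappa+1)=r\restriction\kappa$. By the induction hypothesis and Lemma 2.1(a), $j(r)\restriction\gamma\in H_\gamma$ for all $r\in H_{\kappa_i+1}$. So $A_\gamma$ is directed, and it has size at most $\kappa_i^{++}$ in $M[H_\gamma]$. Assume it is nonempty. It has a lower bound in each of three cases.

* If $\kappa<\gamma<\kappa_1$, use that densely many $r$ have all coordinates below $\kappa$ $C$-prepared for some club $C$. Since $\kappa\in j(C)$, the set $A_\gamma$ has a $\kappa^{++}$-closed member.
* If $\gamma=\kappa_1$, use (†).
* If $i\ge1$, use that densely many $r$ have all coordinates above $\kappa_{i-1}$ forced to be $\kappa_{i-1}^{++}$-closed. So $A_\gamma$ has a $\kappa_i^{++}$-closed member.

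This completes the induction, and Lemma 2.1(a) gives $j''H_{\kappa_i+1}\subseteq H$.

In (II), put $p_1=m$. The lifts to the models $V_\lambda[G_{\kappa_i+1}]$ cohere. Their union $j^+$ maps each $V[G]_{\kappa_i}$ elementarily into $V[G]_{\kappa_{i+1}}$. As $j^+$ is the identity on $V[G]_{\kappa_0}$, we have $V[G]_{\kappa_0}\prec V[G]_{\kappa_1}$. Applying $j^+$ repeatedly shows that the $V[G]_{\kappa_i}$ form an elementary chain. So $j^+$ is elementary on their union.

In (I), put $p_1=m\restriction(\kappa_n+1)$. Given $G\ni p_1$, force with the tail of $j(P)$ below $m$ to obtain $H$ and $j^+$. Since $|P|\le\chi$, the model $M[G]$ is closed under $\chi$-sequences in $V[G]$. By Lemma 2.1(b), the tail therefore adds no $\chi$-sequences to $V[G]$.

Hence the normal fine ultrafilter
$$\{X\in V[G]:X\subseteq\mathcal P(\eta),\ j''\eta\in j^+(X)\}$$
belongs to $V[G]$, being a subset of a set of size $\eta^{++}$ there. Let $j'$ be its ultrapower and $k$ the factor map. As usual, $k$ is the identity on $\eta+1$, so it fixes sets of hereditary size at most $\eta$. ∎

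### Step 1: adding a coherent sequence

At an inaccessible $\alpha$, suppose the earlier stages have added $\mathcal U\restriction\alpha$. Let $B_\alpha$ consist of the sequences $\langle U_\xi:\xi<\rho\rangle$, with $\rho<\alpha^{++}$, of normal measures on $\alpha$ in $V[G_\alpha]$ such that
$$j_{U_\xi}(\mathcal U\restriction\alpha)(\alpha)=\langle U_\zeta:\zeta<\xi\rangle\quad\text{for all }\xi<\rho .$$
Order $B_\alpha$ by end-extension, and let $\mathcal U(\alpha)$ be the union of the generic.

This poset is a subset of $H_{\alpha^{++}}$, and directed sets of size at most $\alpha^+$ have lower bounds. So the iteration is tame, and (†) holds for every $p_0$. Stages from $\alpha$ onward add no subsets of $\alpha$, so $\mathcal U$ is coherent in the extension. The definition is local, so the agreement between $P$ and $j(P)$ required in (I) or (II) holds.

Let $U$ be derived from $j$. In $V[G_\kappa]$, build an $M_U[G_\kappa]$-generic $I$ for that model's $B_\kappa$. This is possible because there are only $\kappa^+$ dense sets to meet, and Lemma 2.3(b) gives the necessary closure.

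Lemma 2.3(d) lifts $j_U$ to the ultrapower by a normal measure $U'\in V[G_\kappa]$, with
$$j_{U'}(\mathcal U\restriction\kappa)(\kappa)=b:=\textstyle\bigcup I.$$
By Lemma 2.3(b), the entries of $b$ are normal measures in $V[G_\kappa]$ and cohere there. Also $\operatorname{lh}b<j_U(\kappa)<\kappa^{++}$. Thus $b^\frown\langle U'\rangle\in B_\kappa$. Let $p_0$ have domain $\{\kappa\}$ and name this condition. **It depends only on $U$.**

We claim that the lift $j^+$ from Lemma 6.1 derives $U'$. Let $A\subseteq\kappa$ be in $V[G]$, hence in $V[G_\kappa]$. Represent its characteristic function by $F':\kappa\to V_\kappa$ as in Lemma 2.3(a). Some $r\in G_\kappa*I$ decides $[F']_U$ over $M_U$, with value $1$ iff $A\in U'$.

The factor map $j_U(V_\kappa)\to j(V_\kappa)$ is the identity on $\kappa^++1$, so it fixes $r\in(H_{\kappa^{++}})^{M_U}$. Thus $r$ decides $j(F')(\kappa)$ in the same way. Finally $r\in G_{\kappa+1}$, because $p_0\in G$. This proves the claim.

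So in the extension, the embedding $j'$ in (I), or $j^+$ in (II), derives the measure $U'\in\mathcal U(\kappa)$. In (I), the properties of $k$ give $j'(\mathcal U)\restriction(\kappa_n+1)=\mathcal U$, and $j'(\kappa_i)=\kappa_{i+1}$ for $i<n$. In (II), $j^+(\mathcal U\restriction\alpha)=\mathcal U\restriction j(\alpha)$ for $\alpha<\lambda$.

### Step 2: the main iteration

Rename that extension $V$, the embedding $j$, and its derived measure $U\in\mathcal U(\kappa)$. Let $P$ be the iteration of Section 4 for $\mathcal U$. Its definition through stage $\alpha$ uses only $\mathcal U\restriction(\alpha+1)$ and $H_{\alpha^{++}}$. So $P$ and $j(P)$ agree as required.

Let $p_0$ have domain $\{\kappa\}$, choose $\delta^\kappa=0$, and put $(\emptyset,\{U\})$ into $K$. It forces $\delta_U=0$.

We verify (†). The lift of $j$ to $N[H_\kappa]$ is a $\kappa$-embedding with $(\delta',s',f')=(0,s,f)$. So it satisfies the conditions of Lemma 4.3.

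The directed set $j''K$ belongs to $M[H]$ and has size at most $\kappa^{++}$, so it has a lower bound in $j(S)$. Take any generic $K'$ containing that bound, and lift $j$ through $K$.

The directed set of Lemma 4.4 belongs to $M[H][K']$, because $g$ and $j\restriction\mathcal H$ do. It has size at most $\kappa^+$. Apply that lemma with $D_\alpha$ the set of conditions whose root has height greater than $\alpha^+$. We get a member whose root has height greater than $\kappa^+$, and which is therefore $\kappa^+$-closed. So $j''g$ has a lower bound in $j(Q)$.

As $K'$ was arbitrary, (†) holds. Lemma 6.1 now applies, and Theorem A gives linearity on the domain of $\mathcal U$.

### Conclusion

For C(1), use (I) with $n=0$. There are only set many normal measures on $\kappa$, so a single $U$ is derived from $\chi$-supercompactness embeddings for arbitrarily large $\chi$. In each step, $p_1=p_0$ depends only on the derived measure. So one generic works for all these embeddings, and $\kappa$ remains supercompact. There are no measurable cardinals above $\kappa$.

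For C(2), use (I) with $n=1$. The closure drops from $\kappa_1^{+6}$ to $\kappa_1^{+4}$ in Step 1, and to $\kappa_1^{++}$ in Step 2. The final embedding still sends $\kappa$ to $\kappa_1$, so it witnesses hugeness.

For C(3), use (II). Here $\lambda=\sup_i\kappa_i$ by Kunen's inconsistency theorem. ∎

## 7. Consequences

Cutting the universe at an inaccessible preserves GCH and linearity. GCH can be forced while preserving a supercompact cardinal [Me2] or I3 [DF].

**Corollary 7.1.** If a supercompact cardinal is consistent, then so is a supercompact cardinal together with GCH and linearity of the Mitchell order at every cardinal. The same holds for I3. In particular, Q1 has a negative answer.

*Proof.* Force GCH, cut at the first inaccessible above $\kappa$ (respectively $\lambda$) if there is one, and apply Theorem C. Under linearity, each measurable cardinal has exactly one $\lhd$-minimal normal measure. ∎

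**Corollary 7.2 (Goldberg's conjecture).** Relative to I3, or to the hypotheses of C(2), linearity of the Mitchell order is consistent with GCH and a proper class of extendible cardinals.

*Proof.* In either extension, the critical point $\kappa$ is huge. So $V_\kappa$ satisfies that there is a proper class of extendible cardinals [Ka, §24]. ∎

**Corollary 7.3.** If a supercompact cardinal is consistent, then it is consistent that the least measurable cardinal is strongly compact and carries exactly one normal measure. In particular, Q2 has a negative answer.

*Proof.* Gitik and Kaplan [GK, Theorems 4.16 and 4.17] force this conclusion from GCH, linearity of the Mitchell order, and a least supercompact cardinal with no measurable above it. Corollary 7.1 supplies such a model, after cutting above its least supercompact if necessary. ∎

There is also a direct route from the stronger hypothesis. In the model of Corollary 7.2, the least measurable limit of strongly compact cardinals is strongly compact [Me1]. None of its normal measures concentrates on measurables, so it has exactly one. The Magidor iteration makes it the least measurable and keeps it strongly compact [Ma]. By Kaplan's bijection [K1], it still has exactly one normal measure.

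The consistency theorems of [AKP] assume GCH and a unique normal measure of order $0$. By Corollary 7.2, these assumptions are consistent with the supercompact cardinals and measurable limits of supercompacts used there, relative to large cardinals alone.

Our results concern normal measures only. They do not establish the consistency of the full Ultrapower Axiom with a supercompact cardinal. We also do not know whether one extendible cardinal suffices to obtain linearity together with an extendible cardinal.
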